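# The Hautus test characterizes stabilizability on Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a control system $\dot x=Ax+Bu$ on a Hilbert space is exponentially stabilizable if and only if it passes the Hautus test uniformly on the closed right half-plane. The $C_0$-semigroup and the admissible control operator are arbitrary. The case $B=0$ is the Gearhart–Prüss theorem. The proof rests on an inequality for the variance of a probability measure attached to each trajectory. The same inequality proves the Russell–Weiss conjecture for all left-invertible semigroups, in particular for all groups, and gives a frequency-domain criterion for null controllability with a sharp bound on the control time. We also show that two Hautus tests decide whether a well-posed system can be exponentially stabilized by a well-posed output-feedback controller, and that regular state feedback does not suffice in general.

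## 1. Introduction and results

The spaces $H,U,Y$ are complex Hilbert spaces of any dimension, and $A$ generates a $C_0$-semigroup $S(t)$ on $H$. We write $\mathbb C_\gamma=\{\operatorname{Re}s>\gamma\}$. An operator-valued function is *proper* if it is bounded and holomorphic on some $\mathbb C_\gamma$.

A control operator $B\in\mathcal B(U,D(A^*)')$ is *admissible* if
$$\Phi_Tu=\int_0^TS(T-t)Bu(t)\,dt$$
defines a bounded map $L^2(0,T;U)\to H$. An observation operator $C\in\mathcal B(D(A),Y)$ is *admissible* if $\|CS(\cdot)x\|_{L^2(0,T)}\le k_T\|x\|$ on $D(A)$. Bounded operators are admissible; see [TW].

We say that $(A,C)$ **passes the Hautus test on** $\Omega\subset\mathbb C$ if there is $h>0$ with
$$\|x\|\le h\big(\|(s-A)x\|+\|Cx\|\big)\qquad(s\in\Omega,\ x\in D(A)).\tag{1}$$

### 1.1 Stabilizability

The pair $(A,B)$ is *optimizable* if every $x_0\in H$ admits a control $u\in L^2(0,\infty;U)$ whose trajectory $x(t)=S(t)x_0+\Phi_tu$ lies in $L^2(0,\infty;H)$.

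A *well-posed state feedback* [M16, Definition 3.5] is an additional output that makes $(A,B)$ a well-posed linear system, with a transfer function $F$ such that $I-F$ has a proper inverse. Feeding this output back to the input gives a well-posed closed-loop system. The feedback is *exponentially stabilizing* if the closed-loop semigroup is exponentially stable.

Mikkola proved that optimizability is equivalent to the existence of such a stabilizing feedback ([M06]; [M16, Corollary 5.2]). He built a general Riccati theory on this condition. That leaves the question of how to recognize optimizable systems from $A$ and $B$.

In finite dimensions the answer is the Hautus test [H]. For $B=0$ it is the Gearhart–Prüss theorem [G, P]. A Hautus-type condition is necessary in general [WR, KWY]. Sufficiency was known for skew-adjoint $A$ with bounded $B$ [L, ZY] and for parabolic systems with finite-dimensional unstable part [BT].

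The most general results I know are due to Kunisch, Wang and Yu [KWY]. They prove sufficiency when the semigroup is uniformly bounded, or when it splits into an exponentially stable part and a part with bounded generator. Trélat, Wang and Xu [TWX] characterized stabilizability by a time-domain inequality and left its relation to Hautus tests open.

We show that no additional assumption is needed.

**Theorem 1.** *Let $B$ be admissible. The following are equivalent.*

1. *$(A^*,B^*)$ passes the Hautus test on $\{\operatorname{Re}s\ge0\}$.*
2. *$(A,B)$ is optimizable.*
3. *$(A,B)$ has an exponentially stabilizing well-posed state feedback.*

*More generally, for $\gamma\in\mathbb R$, a well-posed state feedback with closed-loop growth bound $<\gamma$ exists if and only if $(A^*,B^*)$ passes the test on $\{\operatorname{Re}s\ge\gamma\}$.*

The new implication is $1\Rightarrow2$. The last statement determines the infimum of the achievable growth bounds, and so also characterizes rapid stabilizability.

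For bounded $B$, classical linear-quadratic theory (see [M16, Theorem 1.1]) now shows that condition 1 holds exactly when
$$A^*P+PA-PBB^*P+I=0$$
has a bounded solution $P\ge0$. In that case $u=-B^*Px$ is exponentially stabilizing. For admissible $B$, the integral Riccati equation of [M16, Corollary 7.5] takes its place.

### 1.2 Observability and the Russell–Weiss conjecture

We also use the test on a single vertical line, with two constants $a,b\ge0$:
$$\|x\|^2\le a\|(s-A)x\|^2+b\|Cx\|^2\qquad(\operatorname{Re}s=\sigma,\ x\in D(A)).\tag{2}$$

The pair $(A,C)$ is *final-state observable* in time $T$ if $\|S(T)x\|\le c\|CS(\cdot)x\|_{L^2(0,T)}$ on $D(A)$ for some $c$. It is *exactly observable* in time $T$ if this holds with $\|x\|$ on the left. For admissible $C$, these properties are dual to null controllability and exact controllability of $(A^*,C^*)$.

**Theorem 2.** *Let $C\in\mathcal B(D(A),Y)$. Suppose that (2) holds for every $\sigma\in\mathbb R$, with measurable coefficients $a(\sigma),b(\sigma)$ such that*
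$$T_0:=2\int_{\mathbb R}a(\sigma)\,d\sigma<\infty,\qquad\int_{\mathbb R}\frac{b(\sigma)}{1+|\sigma|}\,d\sigma<\infty.$$
*Then $(A,C)$ is final-state observable in every time $T>T_0$. The factor $2$ cannot be lowered, even for groups with an admissible scalar output.*

Russell and Weiss [RW] considered exponentially stable semigroups with admissible $C$. They conjectured that exact observability is equivalent to the existence of $\rho>0$ with
$$\|(s-A)x\|^2+|\operatorname{Re}s|\,\|Cx\|^2\ge\rho\,|\operatorname{Re}s|^2\|x\|^2\qquad(\operatorname{Re}s<0,\ x\in D(A)).\tag{3}$$

They proved necessity, and sufficiency for bounded $A$. Sufficiency is also known for $\rho=1$ [GC], for normal groups and groups with a restriction on their growth bounds [JZ09], and for analytic semigroups with lower square function estimates [HS]. It fails in general [JZ04], and even for contraction semigroups (Daun and Jacob, as reported in [HS]). For unitary groups, the corresponding resolvent criterion is in [BZ, Mi].

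A semigroup is *left-invertible* if $S(t)$ is bounded below for some, equivalently every, $t>0$. Every group is left-invertible.

**Corollary 3.** *Let $C$ be admissible.*

*(a) If $\|S(t)\|\le Me^{-\varepsilon t}$ with $\varepsilon>0$ and (3) holds, then $(A,C)$ is final-state observable in every time $T>4(M^2+\rho^{-1})/\varepsilon$. In particular, the Russell–Weiss conjecture is true for all left-invertible semigroups.*

*(b) Let $S$ be left-invertible, with no stability assumption. Then $(A,C)$ is exactly observable in some finite time if and only if it passes the Hautus test on $\mathbb C$.*

### 1.3 Output feedback and regularity

Let $\Sigma$ be a well-posed linear system with operators $A,B,C$ and transfer function $G$. A *well-posed controller* is a well-posed system $\Sigma_c$, with input space $Y$, output space $U$ and transfer function $G_c$, such that
$$\begin{bmatrix}I&-G_c\\-G&I\end{bmatrix}$$
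has a proper inverse. It *exponentially stabilizes* $\Sigma$ if the semigroup of the feedback interconnection is exponentially stable.

**Theorem 4.** *A well-posed system is exponentially stabilized by some well-posed controller if and only if both $(A^*,B^*)$ and $(A,C)$ pass the Hautus test on $\{\operatorname{Re}s\ge0\}$. The controller can be chosen so that $\|G_c(s)\|\to0$ uniformly as $\operatorname{Re}s\to\infty$.*

Even with optimizability of $(A,B)$ and $(A^*,C^*)$ as the hypothesis, the known general result needed the wider class of controllers "with internal loop". Whether the internal loop can be removed for infinite-dimensional $U,Y$ is left open after [M16, Corollary 5.7]. The corresponding question about proper controllers is left open in [M07]. Section 5 answers both.

Finally, a well-posed state feedback is *weakly regular* if $F(s)$ has a weak limit as $s\to+\infty$ along the real axis. Regularity is part of a common definition of stabilizability [WC]. It was known that an *optimal* feedback can be irregular [WW, Example 11.5]. We show that *every* stabilizing feedback can be irregular, so regularity cannot be added to Theorem 1.

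**Theorem 5.** *Let $H=\ell^2$, $U=\mathbb C$, $Ae_n=in\,e_n$ for $n\ge1$, and $B=(1,1,\dots)$. Then $B$ is admissible and $(A,B)$ is exactly controllable, but no exponentially stabilizing well-posed state feedback is weakly regular.*

## 2. The variance inequality

Let $C\in\mathcal B(D(A),Y)$. Fix $T>0$ and $x\in D(A)$ with $S(T)x\ne0$, and put
$$z(t)=S(t)x,\qquad\mu=\min_{0\le t\le T}\|z(t)\|>0,\qquad E=\int_0^T\|Cz(t)\|^2\,dt.$$
For $\sigma\in\mathbb R$, define a probability density on $[0,T]$ by
$$p_\sigma(t)=\frac1{Z(\sigma)}\,\frac{e^{2\sigma t}}{\|z(t)\|^2},\qquad Z(\sigma)=\int_0^T\frac{e^{2\sigma t}}{\|z(t)\|^2}\,dt.$$
Let $m(\sigma)$ be its mean and $V(\sigma)>0$ its variance.

Differentiating under the integral gives $m'=2V$. The function $\|z\|^{-2}$ lies between two positive constants, so $m(\sigma)\to0$ as $\sigma\to-\infty$ and $m(\sigma)\to T$ as $\sigma\to+\infty$. Hence
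$$T-m(\gamma)=2\int_\gamma^\infty V(\sigma)\,d\sigma,\qquad T=2\int_{\mathbb R}V(\sigma)\,d\sigma.\tag{4}$$

The Hautus test on the line $\operatorname{Re}s=\sigma$ bounds $V(\sigma)$.

**Lemma 6.** *If (2) holds on the line $\operatorname{Re}s=\sigma$, then*
$$V(\sigma)\le a+b\,\min\Big\{T,\frac1{2|\sigma|}\Big\}\frac{E}{\mu^2}.\tag{5}$$

*Proof.* Write $p,Z,m,V$ for the values at $\sigma$. Define
$$v(t)=\int_0^t(m-r)p(r)\,dr=\int_t^T(r-m)p(r)\,dr.$$
Then $v\in C^1[0,T]$ and $v(0)=v(T)=0$.

Let $w(t)=Z^{1/2}v(t)e^{-\sigma t}z(t)$ on $[0,T]$, and let $w=0$ elsewhere. Then $w$ has compact support, $w\in H^1(\mathbb R;H)\cap L^2(\mathbb R;D(A))$, and on $[0,T]$
$$w'+(\sigma-A)w=Z^{1/2}v'e^{-\sigma t}z.$$
Apply (2) with $s=\sigma+i\xi$ to the Fourier transform $\widehat w(\xi)\in D(A)$, and integrate over $\xi$. Since $Ze^{-2\sigma t}\|z(t)\|^2=1/p(t)$, Plancherel's theorem gives
$$\int_0^T\frac{v^2}{p}\,dt\le a\int_0^T\frac{(v')^2}{p}\,dt+b\int_0^TZv^2e^{-2\sigma t}\|Cz\|^2\,dt.\tag{6}$$
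We treat the three integrals in turn.

Integration by parts gives $\int_0^Tv\,dt=-\int_0^T(t-m)v'\,dt=V$. Since $\int p=1$, the Cauchy–Schwarz inequality yields
$$V^2\le\int_0^T\frac{v^2}p\,dt.$$

Next, $v'=(m-t)p$, so
$$\int_0^T\frac{(v')^2}p\,dt=V.$$

Finally, Cauchy–Schwarz in the two formulas for $v$ gives
$$v(t)^2\le V\int_0^tp(r)\,dr,\qquad v(t)^2\le V\int_t^Tp(r)\,dr.$$
For $\sigma\ge0$, the first bound gives
$$Zv(t)^2e^{-2\sigma t}\le V\int_0^t\frac{e^{2\sigma(r-t)}}{\|z(r)\|^2}\,dr\le\frac V{\mu^2}\min\Big\{T,\frac1{2|\sigma|}\Big\}.$$
For $\sigma<0$, the second bound gives the same final estimate.

Substitute these into (6) and divide by $V$. ∎

Applying Plancherel's theorem to a cut-off trajectory is standard [BZ, Mi]. The function $v/p$ is the Stein kernel of $p$, familiar from one-dimensional Poincaré inequalities. The new point is to build the cutoff from the trajectory itself, so that the estimates from different vertical lines add up through (4).

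## 3. Proof of Theorem 1

We first prove a weak observability inequality with explicit constants. Admissibility is not needed for this step.

**Proposition 7.** *Suppose that $\|S(t)\|\le Me^{\omega t}$ with $\omega\ge0$. Let $\gamma<0$, and suppose that (2) holds with fixed $a,b$ for all $\sigma\in[\gamma,\omega+1]$. Put*
$$\beta=\omega-\gamma,\qquad\tau=2(a+1)(\beta+1)+2M^2.$$
*Then for all $T\ge2\tau$ and $x\in D(A)$,*
$$\|S(T)x\|\le\sqrt2\,M^2e^{2\beta\tau}e^{\gamma T}\|x\|+Me^{\omega T}\sqrt{bT}\,\|CS(\cdot)x\|_{L^2(0,T)}.\tag{7}$$

*Proof.* We may assume $S(T)x\ne0$ and use the notation of Section 2. We have $\|z(T)\|\le Me^{\omega T}\mu$. If $\mu^2\le bTE$, this already proves (7).

Suppose instead that $bTE<\mu^2$. Lemma 6 gives $V(\sigma)\le a+1$ on $[\gamma,\omega+1]$.

For $\sigma>\omega$, the resolvent bound $\|(s-A)^{-1}\|\le M/(\sigma-\omega)$ gives (2) with the constants $M^2/(\sigma-\omega)^2$ and $0$. Hence $V(\sigma)\le M^2/(\sigma-\omega)^2$ there. By (4),
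$$T-m(\gamma)\le2(a+1)(\beta+1)+2M^2=\tau.$$

Thus the nonnegative variable $T-t$ has mean at most $\tau$ under $p_\gamma$. By Markov's inequality, $[T-2\tau,T]$ carries at least half of the mass. Using $\|z(T)\|\le Me^{\omega(T-t)}\|z(t)\|$, we obtain
$$Z(\gamma)\le2\int_{T-2\tau}^T\frac{e^{2\gamma t}}{\|z(t)\|^2}\,dt\le\frac{2M^2e^{2\gamma T}}{\|z(T)\|^2}\cdot\frac{e^{4\beta\tau}-1}{2\beta}.$$
On the other hand, $\|z(t)\|\le Me^{\omega t}\|x\|$ gives
$$Z(\gamma)\ge\int_0^{2\tau}\frac{e^{2\gamma t}}{\|z(t)\|^2}\,dt\ge\frac1{M^2\|x\|^2}\cdot\frac{1-e^{-4\beta\tau}}{2\beta}.$$
Comparing the two bounds gives $\|z(T)\|^2\le2M^4e^{4\beta\tau}e^{2\gamma T}\|x\|^2$. ∎

**Proof of $1\Rightarrow2$.** Let $h$ be the Hautus constant of $(A^*,B^*)$. By the triangle inequality, the test holds with constant $2h$ on $\{\operatorname{Re}s\ge-1/(2h)\}$. So Proposition 7 applies to $(A^*,B^*)$ with $\gamma=-1/(2h)$ and $a=b=8h^2$.

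The number $\tau$ does not depend on $T$. We can therefore fix $T\ge2\tau$ so that the coefficient of $\|x\|$ in (7) is at most $1/2$. For $\varphi\in D(A^*)$ we have $(\Phi_T^*\varphi)(t)=B^*S(T-t)^*\varphi$. By density, there is $c\ge0$ with
$$\|S(T)^*\varphi\|\le\tfrac12\|\varphi\|+c\|\Phi_T^*\varphi\|\qquad(\varphi\in H).\tag{8}$$

We finish by duality and iteration, as in [TWX]. Given $x_0\in H$, the set
$$\mathcal D=\{\Phi_Tu+e:\ \|u\|_{L^2(0,T)}\le c\|x_0\|,\ \|e\|\le\tfrac12\|x_0\|\}$$
is convex and weakly compact. By (8), for every $\varphi\in H$,
$$\operatorname{Re}\langle-S(T)x_0,\varphi\rangle\le\|x_0\|\big(\tfrac12\|\varphi\|+c\|\Phi_T^*\varphi\|\big)=\max_{d\in\mathcal D}\operatorname{Re}\langle d,\varphi\rangle.$$
The separation theorem gives $-S(T)x_0\in\mathcal D$. Thus some control of norm at most $c\|x_0\|$ achieves $\|x(T)\|\le\frac12\|x_0\|$.

Repeat this construction on successive intervals of length $T$. On $[kT,(k+1)T]$, the control has $L^2$ norm at most $c2^{-k}\|x_0\|$, and
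$$\|x(t)\|\le\big(Me^{\omega T}+c\|\Phi_T\|\big)2^{-k}\|x_0\|.$$
Here we used $\|\Phi_t\|\le\|\Phi_T\|$ for $t\le T$. Hence both $u$ and $x$ are square integrable.

**Proof of $2\Rightarrow3$.** This is Mikkola's theorem, quoted in Section 1.1.

**Proof of $3\Rightarrow1$.** We include this known argument for completeness. In an exponentially stable well-posed closed loop with zero external input, the state and control satisfy
$$\|e^{\varepsilon t}x\|_{L^2}+\|e^{\varepsilon t}u\|_{L^2}\le c\|x_0\|$$
for some $\varepsilon,c>0$. Their Laplace transforms are therefore bounded by $c'\|x_0\|$ on the closed right half-plane.

For $\varphi\in D(A^*)$ we have $\frac d{dt}\langle x,\varphi\rangle=\langle x,A^*\varphi\rangle+\langle u,B^*\varphi\rangle$. Taking Laplace transforms gives
$$\langle x_0,\varphi\rangle=\langle\widehat x(\bar s),(s-A^*)\varphi\rangle-\langle\widehat u(\bar s),B^*\varphi\rangle\qquad(\operatorname{Re}s\ge0).$$
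The choice $x_0=\varphi$ yields the test.

The statement for general $\gamma$ follows by applying the equivalence to $(A-\gamma,B)$, which amounts to multiplying all signals by $e^{-\gamma t}$. ∎

## 4. Proofs of Theorem 2 and Corollary 3

### 4.1 The observability estimate

Let $T>T_0$ and $x\in D(A)$ with $S(T)x\ne0$. Integrating (5) over $\mathbb R$ and using (4), we get
$$T\le T_0+\frac E{\mu^2}\int_{\mathbb R}b(\sigma)\min\{2T,|\sigma|^{-1}\}\,d\sigma.$$
Put $M_T=\sup_{0\le t\le T}\|S(t)\|$, so that $\|S(T)x\|\le M_T\mu$. Then
$$\|S(T)x\|^2\le\frac{M_T^2}{T-T_0}\left(\int_{\mathbb R}b(\sigma)\min\{2T,|\sigma|^{-1}\}\,d\sigma\right)\int_0^T\|CS(t)x\|^2\,dt.$$
The constant is finite by hypothesis, and the inequality is trivial when $S(T)x=0$. This proves final-state observability.

### 4.2 Sharpness

Let $L,\kappa>0$ and $H=L^2(-L/2,L/2)$. Define
$$(Af)(\xi)=-f'(\xi)+\kappa\xi f(\xi),\qquad Cf=f(L/2)$$
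on $D(A)=\{f\in H^1:f(-L/2)=f(L/2)\}$. This is a bounded perturbation of the generator of periodic translation. So $A$ generates a group and $C$ is admissible.

For $T<L$, a nonzero smooth $f$ supported in $(-L/2,L/2-T)$ has zero output on $[0,T]$, while $S(T)f\ne0$. Thus final-state observability fails for every $T<L$.

For $\operatorname{Re}s=\sigma$, write $(s-A)f=g_1+g_2$, where $g_1=f'+i(\operatorname{Im}s)f$ and $g_2=(\sigma-\kappa\xi)f$. Then
$$\|(s-A)f\|^2\ge4\operatorname{Re}\langle g_1,g_2\rangle=2\int(\sigma-\kappa\xi)(|f|^2)'\,d\xi=2\kappa\|f\|^2-2\kappa L|Cf|^2.$$
Hence (2) holds on every line with $a=1/(2\kappa)$ and $b=L$.

We also have
$$|\operatorname{Re}\langle(s-A)f,f\rangle|\ge(|\sigma|-\kappa L/2)\|f\|^2.$$
So for $|\sigma|>\kappa L/2$, (2) holds with $a=(|\sigma|-\kappa L/2)^{-2}$ and $b=0$.

Use the first choice for $|\sigma|\le\kappa L/2+\sqrt{2\kappa}$ and the second elsewhere. This gives
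$$T_0=L+\frac8{\sqrt{2\kappa}},$$
which tends to $L$ as $\kappa\to\infty$. The factor $2$ therefore cannot be lowered. This completes the proof of Theorem 2. ∎

**Remark.** Take $\kappa=2/L$ in this example. Then $\|S(t)\|\le e^t$, and (1) holds on $\mathbb C$ with $h=\sqrt L$. A pulse starting near $\xi=0$ grows by a factor arbitrarily close to $e^{h^2/4}$ before it is observed. By duality, the control system $(A^*,C^*)$ has initial states for which no control avoids such an overshoot. The exponential dependence on $h^2$ in Section 3 is thus unavoidable.

### 4.3 Proof of Corollary 3

(a) For $\sigma\le-\varepsilon/2$, condition (3) gives (2) with
$$a(\sigma)=\frac1{\rho\sigma^2},\qquad b(\sigma)=\frac1{\rho|\sigma|}.$$
For $\sigma>-\varepsilon/2$, the resolvent bound gives $a(\sigma)=M^2/(\sigma+\varepsilon)^2$ and $b(\sigma)=0$. Theorem 2 applies with $T_0=4(M^2+\rho^{-1})/\varepsilon$. If $S(T)$ is bounded below, final-state observability implies exact observability.

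(b) For $x\in D(A)$ we have
$$S(t)x=e^{st}x-\int_0^te^{s(t-r)}S(r)(s-A)x\,dr.\tag{9}$$
Choose $c_1>0$ with $\|S(1)x\|\ge c_1\|x\|$ for all $x$. Taking $t=1$ and $\sigma=\operatorname{Re}s<0$ in (9) gives
$$(c_1-e^\sigma)\|x\|\le M_1|\sigma|^{-1}\|(s-A)x\|.$$
Together with the resolvent bound for large positive $\sigma$, this gives $R,c>0$ such that
$$\|x\|\le\frac c{|\sigma|}\|(s-A)x\|\qquad(|\sigma|\ge R).\tag{10}$$

Suppose the test holds on $\mathbb C$. Take $a=b=2h^2$ for $|\sigma|<R$, and take $a=c^2/\sigma^2$, $b=0$ otherwise. Theorem 2 and left-invertibility give exact observability.

Conversely, suppose $(A,C)$ is exactly observable in time $T$. For $x\in D(A^2)$, apply $C$ to (9). Admissibility and Young's convolution inequality give
$$\|CS(\cdot)x\|_{L^2(0,T)}\le e^{|\sigma|T}\big(\sqrt T\|Cx\|+Tk_T\|(s-A)x\|\big).$$
This extends to $D(A)$ by density and proves the test on $\{|\operatorname{Re}s|\le R\}$. Inequality (10) covers the rest of $\mathbb C$. ∎

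## 5. Proof of Theorem 4

A well-posed system is *estimatable* if $(A^*,C^*)$ is optimizable. By Theorem 1, the two tests in Theorem 4 say exactly that $\Sigma$ is optimizable and estimatable.

An *exponential doubly coprime factorization* of a proper function $G$ is a function
$$W=\begin{bmatrix}W_{11}&W_{12}\\W_{21}&W_{22}\end{bmatrix},\qquad W,\,W^{-1}\in H^\infty(\mathbb C_{-\varepsilon};\mathcal B(U\times Y))$$
for some $\varepsilon>0$, such that $W_{11}$ has a proper inverse and $G=W_{21}W_{11}^{-1}$.

We use three known facts.

* **(F1)** The transfer function of an optimizable and estimatable well-posed system has an exponential doubly coprime factorization [M16, Corollary 5.7].
* **(F2)** Every proper function with such a factorization has an optimizable and estimatable well-posed realization [M16, Corollary 5.22]. This goes back to [S, Theorem 4.4].
* **(F3)** Optimizability and estimatability are unchanged by admissible static output feedback. An optimizable and estimatable well-posed system whose transfer function is in $H^\infty(\mathbb C_0)$ is exponentially stable [WR].

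The additional ingredient is an approximation lemma.

**Lemma 8.** *For every proper operator-valued function $R$ there is an entire function $Q$, bounded on every right half-plane, such that $\|Q(s)-R(s)\|\to0$ uniformly as $\operatorname{Re}s\to\infty$.*

*Proof.* Suppose $R$ is holomorphic with $\|R\|\le N$ on $\mathbb C_\omega$. For $c>\omega$, set
$$Q(s)=\frac1{\sqrt\pi}\int_{\mathbb R}R(c+i\eta)\,e^{(s-c-i\eta)^2}\,d\eta.$$
This function is entire and satisfies $\|Q(s)\|\le Ne^{(\operatorname{Re}s-c)^2}$. So it is bounded on vertical strips.

By Cauchy's theorem, $Q$ does not depend on $c$. For $\operatorname{Re}s>\omega$ we may take $c=\operatorname{Re}s$, which gives
$$Q(s)=\frac1{\sqrt\pi}\int_{\mathbb R}R(s+i\eta)e^{-\eta^2}\,d\eta.$$
Hence $\|Q\|\le N$ on $\mathbb C_\omega$. Cauchy's estimate $\|R'(s)\|\le N/(\operatorname{Re}s-\omega)$ now gives
$$\|Q(s)-R(s)\|\le\frac N{\sqrt\pi\,(\operatorname{Re}s-\omega)}.\qquad∎$$

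**Proof of Theorem 4.** The interconnection of $\Sigma$ and $\Sigma_c$ is obtained from the direct sum $\Sigma\oplus\Sigma_c$ by the static feedback $\Lambda$ that interchanges the two output components. The direct sum has transfer function $\mathbf G=\operatorname{diag}(G,G_c)$.

*Necessity.* An exponentially stable interconnection is optimizable and estimatable. By (F3), so is $\Sigma\oplus\Sigma_c$, and hence so is $\Sigma$.

*Sufficiency.* Let $\Sigma$ be optimizable and estimatable, and take $W$ from (F1). Apply Lemma 8 to $R=-W_{11}^{-1}W_{12}$, and set
$$\widetilde W=W\begin{bmatrix}I&Q\\0&I\end{bmatrix}.$$
This function is invertible in $H^\infty(\mathbb C_{-\varepsilon})$ and has the same first column as $W$. On a right half-plane, its second column is
$$\widetilde W_{12}=W_{11}(Q-R),\qquad\widetilde W_{22}=\big(W_{22}-W_{21}W_{11}^{-1}W_{12}\big)+W_{21}(Q-R).$$

The Schur complement in parentheses has the uniformly bounded inverse $(W^{-1})_{22}$. Since $Q-R\to0$ uniformly, a Neumann series shows that $\widetilde W_{22}$ has a proper inverse. Therefore
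$$G_c=\widetilde W_{12}\widetilde W_{22}^{-1}$$
is proper and tends to $0$ uniformly as $\operatorname{Re}s\to\infty$.

Interchanging both the rows and the columns of $\widetilde W$ gives an exponential doubly coprime factorization of $G_c$. By (F2), $G_c$ has an optimizable and estimatable realization $\Sigma_c$.

With $J=\operatorname{diag}(I,-I)$, we have
$$I-\Lambda\mathbf G=\begin{bmatrix}I&-G_c\\-G&I\end{bmatrix}=J\widetilde WJ\begin{bmatrix}W_{11}&0\\0&\widetilde W_{22}\end{bmatrix}^{-1}.$$
The inverse of this function extends to an element of $H^\infty(\mathbb C_{-\varepsilon})$. So $\Sigma_c$ is a well-posed controller, and the closed-loop transfer function
$$\mathbf G(I-\Lambda\mathbf G)^{-1}=\Lambda^{-1}\big((I-\Lambda\mathbf G)^{-1}-I\big)$$
is in $H^\infty(\mathbb C_0)$. By (F3), the interconnection is exponentially stable. ∎

The construction of $G_c$ also works with $\varepsilon=0$. It then shows that every proper function with a doubly coprime factorization over $H^\infty(\mathbb C_0)$ has a proper input-output stabilizing controller. This answers the question of [M07].

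## 6. Proof of Theorem 5

We have
$$\Phi_{2\pi}u=\Big(\int_0^{2\pi}e^{-int}u(t)\,dt\Big)_{n\ge1}.$$
This map is bounded from $L^2(0,2\pi)$ onto $\ell^2$. So $B$ is admissible and $(A,B)$ is exactly controllable. In particular, the conditions of Theorem 1 hold.

Take any exponentially stabilizing well-posed state feedback, with output operator $K$ and transfer function $F$. Put $X=1-F$ and $k_n=Ke_n$. Admissibility of $K$, applied to the eigenvectors, gives $k:=\sup_n|k_n|<\infty$. The standard identity $F'(s)=-K(s-A)^{-2}B$ gives
$$X'(s)=\sum_{n\ge1}\frac{k_n}{(s-in)^2}.\tag{11}$$
Termwise integration extends $X$ meromorphically to $\mathbb C$, with no poles outside $\{in:n\ge1\}$.

In the closed loop, the maps from the external input to the control and to the state have the transfer functions $\Gamma=1/X$ and $(s-A)^{-1}B\,\Gamma(s)$. By exponential stability, both extend to bounded holomorphic functions on $\mathbb C_{-2\delta}$ for some $\delta>0$. The $n$th coordinate of the second function is $\Gamma(s)/(s-in)$. Hence $\Gamma(in)=0$ for all $n\ge1$.

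**Step 1: a consequence of stability.** Define the holomorphic function
$$\Theta(s)=\Gamma(s)\,\overline{X(-2\delta-\bar s)}\qquad(s\in\mathbb C_{-2\delta}).$$
On the line $\operatorname{Re}s=-\delta$ we have $-2\delta-\bar s=s$ and $\Gamma X=1$, so $|\Theta|=1$ there.

By (11), $X'$ is bounded on $\{\operatorname{Re}s\le-\delta\}$. Thus $\Theta(s)=O(1+|s|)$ on $\mathbb C_{-\delta}$, and the Phragmén–Lindelöf principle gives $|\Theta|\le1$ on this half-plane.

The function $\Theta$ vanishes at each point $in$. Dividing by finitely many of the Blaschke factors $(s-in)/(s+2\delta-in)$ preserves the bound $1$. For positive integers $r$, we obtain
$$|\Theta(r)|^2\le\prod_{n=1}^r\frac{r^2+n^2}{(r+2\delta)^2+n^2}\le\Big(1+\frac{2\delta}r\Big)^{-r}\longrightarrow e^{-2\delta}<1.\tag{12}$$

**Step 2: a consequence of regularity.** Suppose that $X(r)\to D$ as $r\to+\infty$. Then $D\ne0$, because $\Gamma$ is bounded.

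The open cone $\Omega=\{s:\operatorname{Im}s<|s|/2\}$ is connected and contains both open real half-axes. On $\Omega$ we have $|s-in|^2\ge(|s|^2+n^2)/2$. By (11), $|X'(s)|\le\pi k/|s|$ there.

The functions $X_r(s)=X(rs)$, $r\ge1$, therefore satisfy $|X_r'(s)|\le\pi k/|s|$ on $\Omega$. Since $X_r(1)$ is bounded, they form a locally bounded family. They converge to $D$ on $(0,\infty)$, so by Vitali's theorem they converge to $D$ on all of $\Omega$.

In particular, $X(-r)\to D$. It follows that
$$|\Theta(r)|=\frac{|X(-r-2\delta)|}{|X(r)|}\longrightarrow1,$$
which contradicts (12). ∎

## References

[BT] M. Badra and T. Takahashi, On the Fattorini criterion for approximate controllability and stabilizability of parabolic systems, *ESAIM Control Optim. Calc. Var.* 20 (2014).

[BZ] N. Burq and M. Zworski, Geometric control in the presence of a black box, *J. Amer. Math. Soc.* 17 (2004).

[G] L. Gearhart, Spectral theory for contraction semigroups on Hilbert space, *Trans. Amer. Math. Soc.* 236 (1978).

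[GC] P. Grabowski and F. M. Callier, Admissible observation operators. Semigroup criteria of admissibility, *Integral Equations Operator Theory* 25 (1996).

[H] M. L. J. Hautus, Stabilization, controllability and observability of linear autonomous systems, *Indag. Math.* 32 (1970).

[HS] B. H. Haak and F. L. Schwenninger, The Hautus test for bounded analytic semigroups, arXiv:2611.38341.

[JZ04] B. Jacob and H. Zwart, Counterexamples concerning observation operators for $C_0$-semigroups, *SIAM J. Control Optim.* 43 (2004).

[JZ09] B. Jacob and H. Zwart, On the Hautus test for exponentially stable $C_0$-groups, *SIAM J. Control Optim.* 48 (2009).

[KWY] K. Kunisch, G. Wang and H. Yu, Frequency-domain criterion on the stabilizability for infinite-dimensional linear control systems, arXiv:2308.15082.

[L] K. Liu, Locally distributed control and damping for the conservative systems, *SIAM J. Control Optim.* 35 (1997).

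[M06] K. M. Mikkola, State-feedback stabilization of well-posed linear systems, *Integral Equations Operator Theory* 55 (2006).

[M07] K. M. Mikkola, Coprime factorization and dynamic stabilization of transfer functions, *SIAM J. Control Optim.* 45 (2007).

[M16] K. M. Mikkola, Riccati equations and optimal control of well-posed linear systems, arXiv:1602.08618.

[Mi] L. Miller, Controllability cost of conservative systems: resolvent condition and transmutation, *J. Funct. Anal.* 218 (2005).

[P] J. Prüss, On the spectrum of $C_0$-semigroups, *Trans. Amer. Math. Soc.* 284 (1984).

[RW] D. L. Russell and G. Weiss, A general necessary condition for exact observability, *SIAM J. Control Optim.* 32 (1994).

[S] O. J. Staffans, Coprime factorizations and well-posed linear systems, *SIAM J. Control Optim.* 36 (1998).

[TW] M. Tucsnak and G. Weiss, *Observation and Control for Operator Semigroups*, Birkhäuser, 2009.

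[TWX] E. Trélat, G. Wang and Y. Xu, Characterization by observability inequalities of controllability and stabilization properties, *Pure Appl. Anal.* 2 (2020); arXiv:1811.01543.

[WC] G. Weiss and R. F. Curtain, Dynamic stabilization of regular linear systems, *IEEE Trans. Automat. Control* 42 (1997).

[WR] G. Weiss and R. Rebarber, Optimizability and estimatability for infinite-dimensional linear systems, *SIAM J. Control Optim.* 39 (2000).

[WW] M. Weiss and G. Weiss, Optimal control of stable weakly regular linear systems, *Math. Control Signals Systems* 10 (1997).

[ZY] Q. Zhou and M. Yamamoto, Hautus condition on the exact controllability of conservative systems, *Internat. J. Control* 67 (1997).
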